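# Heisenberg cosets without rationality: classification of modules and a Hilbert theorem for vertex algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li classified the irreducible modules of the generalized vertex algebra $\Omega_V$, the vacuum space of a Heisenberg algebra in a vertex operator algebra $V$. We prove a classification for the coset $C=\Omega_V^0$ itself. For simple $V$ whose Heisenberg weights form a nondegenerate lattice, every irreducible ordinary $C$-module occurs in an irreducible $V$-module, unique up to spectral flow. No rationality, cofiniteness or tensor category is assumed. We also prove that the invariants of a simple, strongly finitely generated vertex algebra of CFT type under any reductive group are strongly finitely generated. In particular, so are its Heisenberg cosets.

## 1. Introduction

### Conventions

All vertex algebras are complex and graded: $V=\bigoplus_{n\in\mathbb Z}V_n$, with $\dim V_n<\infty$ and $V_n=0$ for $n\ll0$. A conformal vector is not required. We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$, and $\partial$ is the translation operator. *CFT type* means $V=\mathbb C\mathbf 1\oplus V_{>0}$.

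Modules are weak modules. A module is *$\mathbb N$-graded* if $M=\bigoplus_{d\ge0}M(d)$ with $a_{(n)}M(d)\subset M(d+\operatorname{wt}a-n-1)$. It is *grading-restricted* if it has such a grading with all $M(d)$ finite-dimensional. This includes all irreducible ordinary modules of a vertex operator algebra, and it allows logarithmic modules.

A $V$-module $M$ is *$C_1$-cofinite* if $C_1^V(M)=\operatorname{span}\{a_{(-1)}m: a\in V_{>0},\ m\in M\}$ has finite codimension. For subspaces $A\subset V$ and $S\subset M$, put $A\cdot S=\operatorname{span}\{a_{(n)}s: a\in A,\ s\in S,\ n\in\mathbb Z\}$.

We use the Heisenberg setting of [Li1], with the level absorbed into the form. Thus $\mathfrak h\subset V_1$ has a nondegenerate symmetric form,
$$[h(m),h'(n)]=m\langle h,h'\rangle\delta_{m+n,0},$$
and the $h(0)$ act semisimply on $V$. We have $V=\bigoplus_{\alpha\in L}V^\alpha$, where $L\subset\mathfrak h$ is the group generated by the $\mathfrak h$-weights. Put $L^\circ=\{\beta\in\mathfrak h:\langle\beta,L\rangle\subset\mathbb Z\}$.

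Li's category $\mathcal C$ consists of the $V$-modules on which the $h(0)$ act semisimply and $\hat{\mathfrak h}^+=\operatorname{span}\{h(n):n>0\}$ acts locally nilpotently. For $W\in\mathcal C$ the weight spaces are $W^\lambda=F_\lambda\otimes\Omega_W^\lambda$, where $F_\lambda$ is a Fock module and $\Omega_W$ is the space of vectors killed by $\hat{\mathfrak h}^+$. The *Heisenberg coset* is $C=\Omega_V^0$.

### Previous results

**Modules.** Li proved that $\Omega_V$ is a generalized vertex algebra and that $\mathcal C$ is equivalent to the category of $\Omega_V$-$\mathfrak h$-modules. For simple $V$, under rationality assumptions on $L$ and the level, he classified the graded irreducible modules of certain quotients $\Omega_V^A$ by $L^\circ$-orbits of irreducible objects of $\mathcal C$ [Li1, Theorems 3.9, 3.16, 5.13]. These results concern modules on which all the parafermion fields already act.

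Whether every irreducible $C$-module comes from a $V$-module is a further question. It was answered in these cases:

- for regular algebras [KM], and for parafermion algebras at positive integer level [DR];
- assuming that the relevant $C$-modules lie in a vertex tensor category [CKLR, §4];
- for the $\mathfrak{sl}_2$ parafermion algebras, by computing the Zhu algebra [AW].

Huang [H] constructs tensor categories of $C_1$-cofinite modules. However, irreducible coset modules need not be $C_1$-cofinite, and the hypothesis of [CKLR] is not known for them even for $\mathfrak{sl}_2$; see the introduction of [AW].

**Generators.** Li found generators of $\Omega_V$ [Li1, Proposition 3.11]. Strong finite generation of $C$ is a case of the *vertex algebra Hilbert problem* [LiL, §7]: if $V$ is simple and strongly finitely generated and $G$ is reductive, is $V^G$ strongly finitely generated?

Linshaw and collaborators proved this for free field algebras and for families such as affine algebras at generic level [Lin, CL]. Miyamoto [M] proved that $C_2$-cofiniteness passes to finite solvable orbifolds. Riesen [R] solved the Hilbert problem for finite $G$. Heisenberg cosets require $G$ to be a torus.

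### New results

Our first theorem uses the condition
$$\mathbf 1\in V^\alpha\cdot V^{-\alpha}\quad\text{for all }\alpha\in L.\tag{S}$$
It holds for every simple vertex operator algebra, and for affine vertex algebras at every nonzero level (see §2).

**Theorem 1.** *Assume (S). Every grading-restricted $C$-module $M$ carries a natural homomorphism $\mu^M:L\to\operatorname{Aut}_C(M)$, its monodromy, such that:*

*(a) For each $\lambda\in\mathfrak h$, the functor $W\mapsto\Omega_W^\lambda$ is an equivalence, preserving submodule lattices, between*

- *the $W\in\mathcal C$ with weights in $\lambda+L$ and $\Omega_W^\lambda$ grading-restricted, and*
- *the grading-restricted $C$-modules $M$ with $\mu^M_\alpha=e^{-2\pi i\langle\alpha,\lambda\rangle}$ for all $\alpha\in L$.*

*Suppose also that $L$ has a $\mathbb Z$-basis that is linearly independent over $\mathbb C$. Then:*

*(b) Every irreducible grading-restricted $C$-module is isomorphic to $\Omega_W^\lambda$ for some irreducible $W\in\mathcal C$. The possible $\lambda$ form a single coset of $L^\circ$, and each of them determines $W$ up to isomorphism.*

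*(c) Every grading-restricted $C$-module is a direct summand of the vacuum space of a $V$-module on which $\hat{\mathfrak h}^+$ acts locally nilpotently and the $h(0)$ act locally finitely.*

The hypothesis on $L$ holds for every nondegenerate lattice, so it is weaker than Li's. In his setting, the module attached to $\lambda+\beta$ in (b) is the spectral flow $W^{(\beta)}$ [Li1, Proposition 3.18]. Hence irreducible ordinary $C$-modules correspond bijectively to $L^\circ$-orbits of pairs $(W,\lambda)$, with $W\in\mathcal C$ irreducible and $\Omega_W^\lambda$ nonzero and ordinary.

**Theorem 2.** *Let $V$ be of CFT type, and let a reductive group $G$ act rationally on $V$ by graded automorphisms. Suppose $V$ is strongly generated by a finite-dimensional graded $G$-stable subspace $E\subset V_{>0}$ that meets every proper graded ideal trivially. (Such an $E$ exists whenever $V$ is simple and strongly finitely generated.) Then:*

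*(a) $V^G$ is strongly finitely generated.*

*(b) Let $W$ be an $\mathbb N$-graded $C_1$-cofinite $V$-module with a compatible, rational, degree-preserving $G$-action, for example $W=V$. Then every $G$-isotypic component of $W$ is a $C_1$-cofinite $V^G$-module.*

**Corollary 3.** *In the Heisenberg setting, let $V$ be simple, of CFT type and strongly finitely generated, or let $V=V^k(\mathfrak g)$ with $\mathfrak g$ simple and $k\ne0$. Then $C$ is strongly finitely generated. If $W\in\mathcal C$ is $\mathbb N$-graded and $C_1$-cofinite, then every $\Omega_W^\lambda$ is $C_1$-cofinite over $C$.*

In particular, Theorem 1 and Corollary 3 apply to the universal and simple parafermion algebras of every simple Lie algebra at every nonzero level. Theorem 1 makes no claim about $C$-modules with infinite-dimensional graded pieces.

**Sources of the methods.** Inserting auxiliary fields, and the partial translation equations (6.1), appear in [R] for finite groups. The use of Weyl's polarization theorem follows [Lin]. The module $\mathcal D$ in §4 is a version of Li's regular representation [Li2]. The new ingredients are two exchange arguments, Lemmas 3.2 and 6.2. Each exchanges a given field with an auxiliary one and leads to a monic ordinary differential equation.

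## 2. Regularized products

For subspaces $A,B\subset V$ and a vector $w$ in a module, weak associativity gives [LL, §4.5]
$$(A\cdot B)\cdot w=A\cdot(B\cdot w).\tag{2.1}$$
In particular, $V\cdot w$ is the submodule generated by $w$.

If (S) holds for $\alpha$, then $w\in V^\alpha\cdot(V^{-\alpha}\cdot w)$ for every $w$. If it also holds for $\beta$, then $V^{-\alpha}=V^\beta\cdot V^{-\alpha-\beta}$, so it holds for $\alpha+\beta$ by (2.1).

In a simple vertex operator algebra, $V\cdot v=V$ for all $v\neq0$. So (S) holds for $\pm\alpha$ whenever $V^\alpha\ne0$, and hence on all of $L$. In an affine algebra of nonzero level, suitable opposite root vectors satisfy $e_{(1)}f=\mathbf 1$, and (S) follows in the same way.

Let $(a^i)_{i\in I}$ be a finite family in $V$. Choose even locality orders $N_{ij}=N_{ji}\ge0$, and set
$$\mathcal Y_I(z)=\prod_{i<j}(z_i-z_j)^{N_{ij}}\prod_{i\in I}Y(a^i,z_i),\qquad X_I(z)=\mathcal Y_I(z)\mathbf 1 .$$
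By locality the order of the fields is immaterial. Hence $\mathcal Y_I(z)w\in W[[z_I]][\prod z_i^{-1}]$ and $X_I\in V[[z_I]]$.

The coefficients of $\mathcal Y_I(z)w$ span the same space as those of $\prod Y(a^i,z_i)w$. Indeed, a linear functional kills one series if and only if it kills the other, because iterated Laurent series form a field.

We have
$$Y(X_I(s),x)w=\mathcal Y_I(x+s)w\quad\text{in }W((x))[[s_I]].\tag{2.2}$$
This follows by induction on $|I|$: choose $l$ with $z^lY(a^1,z)w\in W[[z]]$, multiply by $(x+s_1)^l$, and apply weak associativity to $a^1$. Consequently,
$$X_{I\sqcup J}(x+s_I,s_J)=\prod_{i\in I,\,j\in J}(x+s_i-s_j)^{N_{ij}}\;Y(X_I(s_I),x)\,X_J(s_J).\tag{2.3}$$
Taking $J=\emptyset$ gives $X_I(x+s)=e^{x\partial}X_I(s)$.

## 3. Monodromy

In §§3–4, $V=\bigoplus_{\alpha\in L}V^\alpha$ is graded by any abelian group $L$, compatibly with weights, and satisfies (S). We call $\alpha$ the *charge*. Put $U=V^0$, and let $M$ be a grading-restricted $U$-module. Define operators $o_k(a)$ of degree $k$, linear in $a\in U$, by
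$$Y_M(a,x)=\sum_k o_k(a)x^{k-\operatorname{wt}a}.$$

Families consist of vectors homogeneous in weight and charge. We take the least even locality orders, and set
$$N_{ii}=0,\qquad N_{IJ}=\sum_{i\in I,\,j\in J}N_{ij},\qquad \delta_I=\sum_{i<j\text{ in }I}N_{ij}-\sum_{i\in I}\operatorname{wt}a^i.$$
The coefficients of $X_I$ in total degree $n$ have weight $n-\delta_I$.

A family is *neutral* if its charges sum to zero. In that case $X_I$ has coefficients in $U$, and we define
$$\Phi_I^k(z)=o_k\big(X_I(z-1)\big)\in\operatorname{End}(M)[[z_i-1:i\in I]].$$
Laurent polynomials in the $z_i$ are regarded as power series in the $z_i-1$. Put $D_i=z_i\,\partial/\partial z_i$ and $D_I=\sum_{i\in I}D_i$. Then
$$Y_M\big(X_I(x(z-1)),x\big)=\sum_kx^{k+\delta_I}\Phi_I^k(z),\qquad D_I\Phi_I^k=(k+\delta_I)\Phi_I^k.\tag{3.1}$$
The first identity is a weight count. For the second, put $s=z-1$. Then $D_I=\sum(1+s_i)\partial_{s_i}$ acts on $X_I(s)$ as $\partial+\operatorname{wt}+\delta_I$, and $o_k(\partial a)=(k-\operatorname{wt}a)o_k(a)$.

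**Lemma 3.1.** *Let $I,J$ be disjoint neutral families, let $d,d'\ge0$, and put $P=\Phi_{I\sqcup J}^{d'-d}|_{M(d)}$. Then $P=\sum_eP_e$ with $D_JP_e=eP_e$, where $e$ runs over the integers with*
$$\delta_J-d\le e\le\delta_J+N_{IJ}+d'.$$
*Moreover, if $\Theta_r$ is the coefficient of $y^r$ in $\prod_{i\in I,j\in J}(z_i-yz_j)^{-N_{ij}}$, then*
$$\Phi_I^{d'-d-k}\,\Phi_J^k\big|_{M(d)}=\sum_{r=0}^{k+d}\Theta_r\,P_{k+\delta_J-r}.\tag{3.2}$$

*Proof.* Let $\Pi(z_I,z_J)=\prod_{i\in I,j\in J}(z_i-z_j)^{N_{ij}}$. Let $H(x,y,s)$ be the $\operatorname{Hom}(M(d),M(d'))$-component of
$$\Pi(x+s_I,y+s_J)\,Y_M(X_I(s_I),x)\,Y_M(X_J(s_J),y).$$
By locality and associativity in $M$, each $s$-coefficient of $H$ is the expansion of a rational function with poles only at $x=0$, $y=0$ and $x=y$. By (2.3), its expansion at $x=y$ is the corresponding coefficient of
$$Y_M\big(X_{I\sqcup J}(x-y+s_I,s_J),y\big),$$
which contains no negative powers of $x-y$.

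Thus every $s$-coefficient of $H$ is a Laurent polynomial in $x,y$. It follows that $H$ is unchanged when the two operators are interchanged, and that $H(1,1,z-1)=P$.

Substitute $x=1$, $s_I=z_I-1$ and $s_J=y(z_J-1)$. By (3.1) the result is
$$\sum_ey^eP_e:=\Pi(z_I,yz_J)\sum_ky^{k+\delta_J}\,\Phi_I^{d'-d-k}\Phi_J^k\big|_{M(d)},$$
and $D_JP_e=eP_e$. Only $k\ge-d$ contributes, which gives the lower bound on $e$. With the operators in the opposite order only $k\le d'$ contributes, which gives the upper bound.

Setting $y=1$ gives $P=\sum P_e$. Dividing by $\Pi(z_I,yz_J)$ gives (3.2). ∎

In each monomial of $\Theta_r$, the exponent of $z_j$ for $j\in J$ lies in $[0,r]$. The exponent of $z_i$ for $i\in I$ lies in $[-N_{iJ}-r,\,-N_{iJ}]$.

**Lemma 3.2 (exchange).** *Let $A$ be a neutral family with an index $1$ of charge $\alpha$. Let $B=\{p,q\}$ be a disjoint pair with charges $\alpha,-\alpha$. Put $k=d'-d$ and $\eta=\operatorname{wt}a^p-\operatorname{wt}a^1$. Then*
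$$Q=\Phi_A^k\Phi_B^0|_{M(d)}\qquad\text{and}\qquad Q'=\Phi_B^0\Phi_A^k|_{M(d)}$$
*are finite sums of eigenvectors of $D_1-D_p$ with integer eigenvalues. For $Q$ these are at least $\eta-N_{1p}-N_{pq}-2d$. For $Q'$ they are at most $\eta+N_{1p}+N_{1A}+2d'$.*

*Proof.* The pair $B'=\{1,q\}$ and its complement in $A\sqcup B$ are also neutral. We have
$$D_1-D_p=D_{B'}-D_B,\qquad \delta_{B'}-\delta_B=\eta+N_{1q}-N_{pq}.$$
Apply Lemma 3.1 to $P=\Phi^k_{A\sqcup B}|_{M(d)}$ with $J=B'$. It shows that $P$ is a finite sum of $D_{B'}$-eigenvectors with integer eigenvalues between
$$\delta_{B'}-d\qquad\text{and}\qquad \delta_{B'}+N_{1A}+N_{1p}+N_{pq}+N_{qA}-N_{1q}+d'.$$
Since the $D_i$ commute, the same holds for each eigencomponent of $P$ under $D_A$ or $D_B$.

For $Q$, use (3.2) with $(I,J)=(A,B)$, so that $0\le r\le d$. On the component of $P$ in the $r$-th term, $D_B=\delta_B-r$. A monomial of $\Theta_r$ shifts $D_1-D_p$ by an integer at least $-N_{1p}-N_{1q}-2r$. The eigenvalues on this term are therefore integers at least
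$$\eta-N_{1p}-N_{pq}-d-r.$$

For $Q'$, use $(I,J)=(B,A)$, so that $0\le r\le d'$. On the component of $P$ in the $r$-th term, $D_A=k+\delta_A-r$. Hence $D_B=\delta_B+N_{pA}+N_{qA}+r$ by (3.1). A monomial of $\Theta_r$ shifts $D_1-D_p$ by an integer at most $N_{pA}+2r$. The eigenvalues on this term are therefore integers at most
$$\eta+N_{1p}+N_{1A}+d'+r.\qquad∎$$

Let $\mathcal E\subset\mathbb C[[z-1]]$ be the span of the series $z^\rho(\log z)^j$, for $\rho\in\mathbb C$ and $j\ge0$. It consists of all series killed by a nonzero polynomial in $z\,d/dz$. The operator $\tau=\exp(2\pi i\,z\,d/dz)$ is a ring automorphism of $\mathcal E$, with fixed subring $\mathbb C[z^{\pm1}]$. Write $\tau_i$ for $\tau$ in the variable $z_i$.

**Proposition 3.3.** *Let $A$ range over the neutral families.*

*(a) The matrix entries of $\Phi_A^k|_{M(d)}$ lie in $\mathcal E^{\otimes A}$.*

*(b) There is a unique homomorphism $\mu:L\to\operatorname{Aut}_U(M)$ such that $\tau_i\Phi_A^k=\mu_\alpha\Phi_A^k$ whenever $a^i$ has charge $\alpha$. The $\mu_\alpha$ preserve degrees and commute with all homomorphisms of grading-restricted $U$-modules.*

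*(c) If $\mu=1$, then $\Phi_A^{d'-d}|_{M(d)}$ is a Laurent polynomial whose $z_1$-exponents lie in $[-K,\,N_{1A}+K']$. Here $K$ depends only on $(a^1,d)$, and $K'$ only on $(a^1,d')$.*

*Proof.* Let $a^1$ have charge $\alpha$. For a pair $B=\{p,q\}$ we have $X_B(s,0)=s^{N_{pq}}Y(a^p,s)a^q$. So (S) provides finitely many pairs $B_t$ of charges $(\alpha,-\alpha)$, and multiples $\varphi_t$ of Taylor coefficient functionals, such that
$$\sum_t\varphi_t(\Phi^0_{B_t})=\operatorname{id}_M.\tag{3.3}$$
Fix these data for each $\alpha$.

(a) By Lemma 3.2 there is a monic polynomial $f$, say of degree $n$, such that $f(D_1-D_p)$ kills every $\Phi_A^k\Phi^0_{B_t}|_{M(d)}$. Apply $\varphi_t$ and sum over $t$. This gives
$$\sum_{j=0}^n\big(D_1^{n-j}\Phi_A^k\big)c_j=0,\qquad c_j\in\operatorname{End}M(d),\quad c_0=1.$$
By the adjugate identity, the monic scalar polynomial $\det\big(\sum_jc_jD_1^{n-j}\big)$ kills $\Phi_A^k|_{M(d)}$. The same argument applies to every index of $A$, which proves (a).

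(b) By Lemma 3.2, $\tau_1Q=\tau_pQ$ and $\tau_1Q'=\tau_pQ'$. Define
$$\mu_\alpha=\sum_t\varphi_t(\tau_p\Phi^0_{B_t}).$$
This operator preserves degrees, and the formula shows that it is natural in $M$. Applying (3.3) to the two identities gives
$$\tau_1\Phi_A^k=\Phi_A^k\mu_\alpha=\mu_\alpha\Phi_A^k .$$

By (S) and (2.1), $V^\alpha\cdot V^{-\alpha}=U$. So the coefficients of the $\Phi_A^k$, for pairs $A$ of charges $(\alpha,-\alpha)$, span $o_k(U)$. Thus $\mu_\alpha$ commutes with $U$. Uniqueness follows from (3.3).

By (3.1), $\prod_{i\in A}\tau_i$ fixes $\Phi_A^0$. Applied to pairs, this gives $\mu_\alpha\mu_{-\alpha}=1$. Applied to triples, it gives $\mu_\alpha\mu_\beta\mu_{-\alpha-\beta}=1$, because $\mathbf 1\in V^\alpha\cdot(V^\beta\cdot V^{-\alpha-\beta})$. Hence $\mu$ is a homomorphism into $\operatorname{Aut}_U(M)$.

(c) All matrix entries are fixed by every $\tau_i$, so they are Laurent polynomials. Suppose $z_1^e$ occurs in $\Phi_A^{d'-d}|_{M(d)}$. By (3.3), some $z_1^ez_p^{e'}$ occurs in $Q$ for some $B=B_t$. Here $e'$ is one of the finitely many $z_p$-exponents of the $\Phi^0_{B_t}|_{M(d)}$.

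Lemma 3.2 gives $e\ge e'+\eta-N_{1p}-N_{pq}-2d$. This yields a lower bound depending only on $a^1$ and $d$. The upper bound follows in the same way from $Q'$ and the exponents of the $\Phi^0_{B_t}|_{M(d')}$. ∎

## 4. Lifting modules

An *$L$-graded $V$-module* is a module $W=\bigoplus_{\alpha\in L}W^\alpha$ with $V^\alpha\cdot W^\beta\subset W^{\alpha+\beta}$.

**Lemma 4.1.** *The functor $W\mapsto W^0$ from $L$-graded $V$-modules to $U$-modules is fully faithful. It identifies the graded submodules of $W$ with the $U$-submodules of $W^0$.*

*Proof.* Every $w\in W^\alpha$ lies in $V^\alpha\cdot(V^{-\alpha}\cdot w)$. So every graded module is generated by its charge-zero part. For a $U$-submodule $M\subset W^0$, we have $(V\cdot M)^0=M$. This proves faithfulness and the assertion about submodules.

The graph of a $U$-homomorphism $W_1^0\to W_2^0$ generates a graded submodule $\Gamma\subset W_1\oplus W_2$, and $\Gamma^0$ is that graph. The kernel and cokernel of $\Gamma\to W_1$ have trivial charge-zero part, so they vanish. Thus $\Gamma$ is the graph of an extension of the given homomorphism. ∎

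**Proposition 4.2.** *A grading-restricted $U$-module $M$ is the charge-zero part of an $L$-graded $V$-module if and only if $\mu=1$.*

*Proof.* Suppose $M=W^0$. By (2.2) and (3.1), the $\Phi_A^km$ are the homogeneous components of $\mathcal Y_A(z)m$. These are Laurent polynomials, so $\mu=1$.

For the converse, we first construct a module of linear functionals.

*Step 1: the module $\mathcal D$.* Let $\mathcal D$ consist of the linear functionals $f$ on $V$ with the following property. For every $u\in V$ there is $K\ge0$ such that
$$(1+x)^Kf(Y(u,x)b)\in x^{2K}\mathbb C[x^{-1}]\qquad\text{for all }b\in V.\tag{4.1}$$
Thus $f(Y(u,x)b)$ is rational, and its poles at $-1$ and $\infty$ have order at most $K$. Put $x=z-1$, and define $(Y(u,z)f)(b)$ to be the expansion of this function at $z=0$. Then $Y(u,z)f\in z^{-K}V^*[[z]]$ and $Y(\mathbf 1,z)f=f$.

Fix $f\in\mathcal D$ and $u,v\in V$. Choose $K$ valid for both $u$ and $v$, and let $N$ be a locality order. The series
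$$g_b(x,y)=(1+x)^K(1+y)^K(x-y)^Nf\big(Y(u,x)Y(v,y)b\big)$$
has exponents bounded below. By (4.1) and locality, its degree in each variable is at most $2K+N$. So it is a Laurent polynomial. Put
$$R_b(z,w)=\frac{g_b(z-1,w-1)}{z^Kw^K(z-w)^N}.$$

By definition, $(Y(v,w)f)(Y(u,x)b)$ is the expansion of $R_b(1+x,w)$ at $x=w=0$. The order of expansion is irrelevant, because $1+x-w$ is a unit in $\mathbb C[[x,w]]$.

The coefficient of $w^j$ is rational in $x$, with poles only at $0,-1,\infty$. Its pole order is at most $2K+N+j$ at $-1$ and at most $K$ at $\infty$. These bounds do not depend on $b$, so the coefficients of $Y(v,w)f$ lie in $\mathcal D$.

It also follows that $(Y(u,z)Y(v,w)f)(b)$ is the expansion of $R_b$ in $\mathbb C((z))((w))$. By symmetry, $(Y(v,w)Y(u,z)f)(b)$ is its expansion in $\mathbb C((w))((z))$. By associativity in $V$, $(Y(Y(u,t)v,w)f)(b)$ is the expansion of $R_b(w+t,w)$ in $\mathbb C((w))((t))$. These three expansions give the Jacobi identity, so $\mathcal D$ is a $V$-module.

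Let $\mathcal D^\alpha\subset\mathcal D$ consist of the functionals that vanish on $V^\beta$ for $\beta\ne-\alpha$. Then $V^\beta\cdot\mathcal D^\alpha\subset\mathcal D^{\alpha+\beta}$.

*Step 2: embedding $M$.* Assume $\mu=1$. For $m\in M(d)$ and $m'\in M(d')^*$, define
$$f_{m',m}(a)=\langle m',Y_M(a,1)m\rangle\qquad(a\in U),$$
and extend by zero on the other charges. For a neutral pair $A$ with $a^1=u$ and $a^2=b$,
$$x^{N_{12}}f_{m',m}(Y(u,x)b)=\langle m',\Phi_A^{d'-d}(1+x,1)m\rangle .$$
Proposition 3.3(c) therefore gives $f_{m',m}\in\mathcal D^0$. It also shows that the pole order of $Y(u,z)f_{m',m}$ is bounded independently of $m'$ and $d'$.

The map $m\mapsto f_{m',m}$ is a $U$-homomorphism. Indeed, for $a,b\in U$, the rational function $\langle m',Y_M(Y(a,z-1)b,1)m\rangle$ expands at $z=0$ to $\langle m',Y_M(b,1)Y_M(a,z)m\rangle$.

Since $f_{m',m}(\mathbf 1)=\langle m',m\rangle$, these maps together embed $M$ in $\prod_{m'}\mathcal D$. Consider the elements of this product that, for each $u$, are killed by $u_{(n)}$ for $n\gg0$. By the commutator formula they form a $V$-module, and by the uniform bound it contains $M$.

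Let $W=V\cdot M$ in this module. Since $V^\alpha\cdot M\subset\prod_{m'}\mathcal D^\alpha$, the sum $W=\sum_\alpha V^\alpha\cdot M$ is direct. Its charge-zero part is $M$. ∎

## 5. Proof of Theorem 1

Return to the Heisenberg setting, where $U=F_0\otimes C$. Let $M$ be a grading-restricted $C$-module. Let $\Lambda:\mathfrak h\to\operatorname{End}_C(M)$ be linear, with commuting degree-preserving values.

Define a grading-restricted $U$-module $M_\Lambda=F_0\otimes M$ by letting $h(n)$ act on $F_0$ for $n\neq0$, and letting $h(0)$ act as $1\otimes\Lambda(h)$. Its monodromy commutes with all $h(n)$, so it has the form $1\otimes\mu^{M,\Lambda}$. Define $\mu^M=\mu^{M,0}$.

**Lemma 5.1.** $\mu_\alpha^{M,\Lambda}=e^{2\pi i\Lambda(\alpha)}\mu_\alpha^M$.

*Proof.* Take homogeneous $u\in\Omega_V^\alpha$ and $v\in\Omega_V^{-\alpha}$. Since $[h(n),Y(u,x)]=\langle h,\alpha\rangle x^nY(u,x)$, we have the usual $Z$-operator factorization
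$$Y(u,x)v=\exp\Big(\sum_{n>0}\frac{\alpha(-n)}{n}x^n\Big)\mathbf 1\otimes Z_{u,v}(x),\qquad Z_{u,v}(x)\in C((x)).$$
The commutator and iterate formulas show that $V^\alpha\cdot V^{-\alpha}$ is generated by $\Omega_V^\alpha\cdot\Omega_V^{-\alpha}$ under the $h(n)$. So, by (S), $\mathbf 1$ is in the span of the coefficients of the $Z_{u,v}$.

Let $A$ be the pair $(u,v)$. Restrict $\Phi_A^0(z,1)$ to $\mathbf 1\otimes M\subset M_\Lambda$, and project back to $\mathbf 1\otimes M$. In normally ordered products of Heisenberg fields only the zero modes then contribute, with $\alpha(-n)$ contributing $(-1)^{n-1}\Lambda(\alpha)$. The result is
$$z^{\Lambda(\alpha)}\Psi(z),\qquad \Psi(z)=(z-1)^{N_{12}}\,o_0\big(Z_{u,v}(z-1)\big).$$

The case $\Lambda=0$ gives $\tau\Psi=\mu_\alpha^M\Psi$. Both monodromies commute with $\Lambda(\alpha)$, by naturality. Applying $\tau$ to $z^{\Lambda(\alpha)}\Psi$ therefore gives
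$$\big(\mu_\alpha^{M,\Lambda}-e^{2\pi i\Lambda(\alpha)}\mu_\alpha^M\big)\Psi=0.$$
As $u,v$ vary, the span of the coefficients of $\Psi$ contains $\operatorname{id}_M$. ∎

We next check that $\hat{\mathfrak h}^+$ acts locally nilpotently on any $V$-module generated by $M_\Lambda$. Extend the notation $o_k(v)$ to $v\in V$. Then
$$[h(n),o_k(v)]=\sum_{j\ge0}\binom nj o_{k-n}(h(j)v).$$
So a product of positive modes with index sum $n$ sends $o_k(v)m$ into the span of vectors $o_{k'}(v')m'$ with
$$\operatorname{wt}v'\le\operatorname{wt}v,\qquad \deg m'\le\deg m,\qquad k'\le k+\deg m-n.$$
Here $v'$ and $m'$ range over fixed finite-dimensional spaces. These vectors therefore vanish for large $n$.

**(a)** A module $W\in\mathcal C$ with weights in $\lambda+L$ is $L$-graded, and its submodules and homomorphisms are automatically graded. Its charge-zero part is $W^\lambda=M_\Lambda$, with $M=\Omega_W^\lambda$ and $\Lambda=\langle\lambda,\cdot\rangle$.

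The functor $M\mapsto F_\lambda\otimes M$ is fully faithful and preserves submodule lattices. By Lemma 4.1, the same is true of $W\mapsto\Omega_W^\lambda$.

By Proposition 4.2 and Lemma 5.1, $M_\Lambda$ extends to an $L$-graded $V$-module exactly when $\mu_\alpha^M=e^{-2\pi i\langle\alpha,\lambda\rangle}$ for all $\alpha$. The extension lies in $\mathcal C$: local nilpotence was checked above, and $h(0)$ acts on $V^\alpha\cdot M_\Lambda$ as $\langle h,\lambda+\alpha\rangle$.

**(b)** If $M$ is irreducible, Schur's lemma shows that $\mu^M$ is a character of $L$. By the hypothesis on $L$, it equals $e^{-2\pi i\langle\cdot,\lambda\rangle}$ for some $\lambda$, unique modulo $L^\circ$. Now apply (a).

**(c)** Let $\alpha_1,\dots,\alpha_r$ be the given basis of $L$. The $\mu^M_{\alpha_j}$ are commuting, degree-preserving automorphisms. Choose a logarithm of each eigenvalue, and use the logarithmic series on the unipotent parts. This gives commuting, degree-preserving logarithms in $\operatorname{End}_C(M)$.

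Put $\Lambda(\alpha_j)=-(2\pi i)^{-1}\log\mu^M_{\alpha_j}$, and let $\Lambda$ vanish on a complement of $\mathbb CL$. By Lemma 5.1, $M_\Lambda$ has trivial monodromy. So it is the charge-zero part of an $L$-graded $V$-module.

The $h(0)$ act locally finitely on this module, since it is generated by $M_\Lambda$. The charge-zero summand of its vacuum space is $M$. ∎

## 6. Proof of Theorem 2

Now put $U=V^G$. Let $W$ be as in Theorem 2(b), and let $S$ be a graded $G$-stable complement of $C_1^V(W)$. It is finite-dimensional. For $W=V$ we have $S=\mathbb C\mathbf 1$.

In this section all locality orders equal one sufficiently large even integer $N$. For $t=a^1\otimes\dots\otimes a^r$ and $w\in S$, put
$$X(t)=\mathcal Y_{\{1,\dots,r\}}(z)\mathbf 1,\qquad X_W(t\otimes w)=\prod_iz_i^N\;\mathcal Y_{\{1,\dots,r\}}(z)w,$$
and extend linearly. The inputs will lie in a fixed finite sum of weight spaces, so for large $N$ both are power series. They are $G$-equivariant. They are unchanged when the inputs and the variables are permuted simultaneously.

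Write $\partial_i=\partial/\partial z_i$ and $\partial_I=\sum_{i\in I}\partial_i$. Let $\varepsilon:V\to\mathbb C$ take the coefficient of $\mathbf 1$.

### An invariant determinant

**Lemma 6.1.** *Let $A=E\cap V_p$ have dimension $n>0$. There are weights $p_1,\dots,p_n$ and an invariant tensor*
$$c\in\big({\textstyle\bigwedge^n}A\otimes V_{p_1}\otimes\dots\otimes V_{p_n}\big)^G\subset V^{\otimes 2n}$$
*such that $\varepsilon X(c)\neq0$.*

*Proof.* For $0\ne e\in A$, the space $\sum_k\partial^k(V\cdot e)$ is a graded ideal, so it equals $V$. Since $\varepsilon\partial=0$, we get $\varepsilon(V\cdot e)\ne0$.

Hence the functionals $e\mapsto\varepsilon(v_{(\operatorname{wt}v+p-1)}e)$, for homogeneous $v$, span $A^*$. Choose vectors $v_i\in V_{p_i}$ and a basis $e_j$ of $A$ with
$$\varepsilon(Y(v_i,x)e_j)=\delta_{ij}x^{-p_i-p}.$$
Put
$$c'=\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,e_{\sigma(1)}\otimes\dots\otimes e_{\sigma(n)}\otimes v_1\otimes\dots\otimes v_n .$$

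By weights, $\varepsilon(Y(a,x)b)\in\varepsilon(a)\varepsilon(b)+x^{-1}\mathbb C[x^{-1}]$. Comparing coefficients of $x^m$ in (2.3), with $m=N|I||J|$, gives
$$\partial_I^m\,\varepsilon X_{I\sqcup J}=m!\,(\varepsilon X_I)(\varepsilon X_J).$$
Use this to split off the pairs of slots $\{i,n+i\}$ one at a time. The resulting differential operator sends $\varepsilon X(c')$ to a nonzero multiple of
$$\det\big(\varepsilon X(e_j\otimes v_i)(z_i,z_{n+i})\big)_{i,j}=\prod_i(z_{n+i}-z_i)^{N-p_i-p}.$$
So $\varepsilon X(c')\neq0$.

Let $c$ be the projection of $c'$ onto the invariants. Since $\varepsilon X$ is $G$-invariant, $\varepsilon X(c)=\varepsilon X(c')$. ∎

The tensor $c$ does not depend on $N$. Fix one for each nonzero homogeneous component of $E$, and then fix $N$.

### The differential equation

Put $C_2^U(W)=\operatorname{span}\{a_{(n)}w:a\in U,\ w\in W,\ n\le-2\}$. It is contained in $C_1^U(W)$.

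**Lemma 6.2 (exchange).** *Let $A_1,\dots,A_r$ be homogeneous components of $E$, and let $1\le j\le r$. There are $K\ge1$ and vectors $a_k\in U_k$, for $1\le k\le K$, such that for all $t\in A_1\otimes\dots\otimes A_r\otimes S$,*
$$\partial_j^KX_W(t)+\sum_{k=1}^K(a_k)_{(-1)}\,\partial_j^{K-k}X_W(t)\equiv0\pmod{C_2^U(W)}.$$

*Proof.* Let $c$ be the tensor attached to $A=A_j$, and let $n=\dim A$. Label the slots of $c$ by $I=\{1,\dots,2n\}$. Relabel the $r$ field slots of $t$ by a disjoint set $J$, with the distinguished slot called $0$.

By (2.2), translating the variables $z_I$ by $x$ in $X_W(c\otimes t)$ gives
$$\prod_{i\in I}\Big[(x+z_i)^N\prod_{l\in J}(x+z_i-z_l)^N\Big]\;Y_W(X(c),x)\,X_W(t).$$
The scalar factor is monic in $x$, of degree $m=2nN(r+1)$. The coefficients of $X(c)$ lie in $U$. For $a\in U$, the series $Y_W(a,x)w$ is congruent modulo $C_2^U(W)$ to $a_{(-1)}w$ plus negative powers of $x$.

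Thus the class $P$ of $X_W(c\otimes t)$ modulo $C_2^U(W)$ satisfies
$$\partial_I^{m+1}P=0,\qquad \partial_I^mP\equiv m!\,X(c)_{(-1)}X_W(t).\tag{6.1}$$

The slots $0,1,\dots,n$ of $c\otimes t$ lie in $A$, and the tensor is alternating in the slots $1,\dots,n$. Since $\bigwedge^{n+1}A=0$, we have Cramer's identity
$$c\otimes t=\sum_{i=1}^n(0\;i)(c\otimes t),$$
where $(0\;i)$ interchanges two slots. Hence $P=\sum_iP^{(i)}$, where $P^{(i)}$ is $P$ with $z_0$ and $z_i$ interchanged.

By (6.1), $(\partial_I+\partial_0-\partial_i)^{m+1}$ kills $P^{(i)}$. Therefore
$$\prod_{i=1}^n(\partial_I+\partial_0-\partial_i)^{m+1}P=0 .$$
Apply $\partial_I^m$ and use both parts of (6.1). We obtain
$$\prod_{i=1}^n(\partial_0-\partial_i)^{m+1}\big[X(c)_{(-1)}X_W(t)\big]\equiv0.\tag{6.2}$$

Write this operator as $\sum_{k=0}^Kq_k(\partial_1,\dots,\partial_n)\,\partial_0^{K-k}$. Here $K=n(m+1)$, $q_0=1$, and $q_k$ is homogeneous of degree $k$.

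By Lemma 6.1, after rescaling $c$, some monomial $z_I^\nu$ has coefficient $\mathbf 1$ in $X(c)$. The coefficient $a_k$ of $z_I^\nu$ in $q_kX(c)$ then lies in $U_k$. Taking the coefficient of $z_I^\nu$ in (6.2) proves the lemma. ∎

### Reduction to products of bounded length

We use the standard increasing filtration, as in [Li3], and include the argument for modules. For $k\ge1$ the iterate formula reads
$$(e_{(-k)}a)_{(n)}=\sum_{j\ge0}\binom{k+j-1}{j}\Big(e_{(-k-j)}a_{(n+j)}-(-1)^ka_{(n-k-j)}e_{(j)}\Big).\tag{6.3}$$
It shows inductively that $C_1^V(W)$ is spanned by the vectors $e_{(-k)}w$ with $e\in E$ and $k\ge1$. By induction on degree, $W$ is spanned by the monomials
$$e^1_{(-n_1)}\cdots e^r_{(-n_r)}s\qquad(e^i\in E\text{ and }s\in S\text{ homogeneous},\ n_i\ge1).\tag{6.4}$$

Let $\mathcal F_qW$ be the span of those with $\sum\operatorname{wt}e^i+\deg s\le q$, and define $\mathcal F_pV$ likewise. Then $W(d)\subset\mathcal F_dW$. For $a\in\mathcal F_pV$ we claim
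$$a_{(n)}\mathcal F_qW\subset\mathcal F_{p+q}W,\qquad\text{and}\qquad a_{(n)}\mathcal F_qW\subset\mathcal F_{p+q-1}W\ \text{ if }n\ge0.\tag{6.5}$$

Induct on $p+q$. First let $a=e\in E$. The case $n<0$ is the definition. For $n\ge0$, commute $e_{(n)}$ to the right. Its commutator with a mode of $e'$ involves only vectors of weight less than $\operatorname{wt}e+\operatorname{wt}e'$, so induction applies. Also $\deg(e_{(n)}s)<\operatorname{wt}e+\deg s$. This proves the claim for $e$. For a monomial $a=e_{(-k)}a'$, use (6.3), the case just proved, and induction.

By (6.5), the negative modes of $E$ commute on $\operatorname{gr}W$. So there is a $G$-equivariant surjection
$$\mathcal P\otimes S\to\operatorname{gr}W,\qquad \mathcal P=\operatorname{Sym}\Big(\bigoplus_{n\ge1}E_{(-n)}\Big).$$
By (6.3) and (6.5), if $a\in V$ is a monomial, then $a_{(-1)}$ acts on $\operatorname{gr}W$ as the corresponding element of $\mathcal P$.

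For a finite-dimensional $G$-module $A$, Weyl's theorem [W, Theorem 2.5.A] says that $\operatorname{Sym}(A^{\oplus\infty})^G$ is generated by the polarizations of generators of $\operatorname{Sym}(A^{\oplus\dim A})^G$. The latter algebra is finitely generated, by Hilbert's theorem. So the former is generated in bounded degree.

Fix an irreducible $G$-module $\rho$, and denote isotypic components by a superscript $\rho$. Apply the preceding fact to $A=E\oplus(S\otimes\rho^*)$. Take the part of degree zero in the copies of $S\otimes\rho^*$, and the part linear in one copy. We obtain an integer $b$ such that:

- $\mathcal P^G$ is generated as an algebra in polynomial degrees at most $b$;
- $(\mathcal P\otimes S)^\rho$ is generated over $\mathcal P^G$ in polynomial degrees at most $b$.

Let $B_W$ be the span of the monomials (6.4) with $r\le b$, and define $B_V$ likewise. Put
$$U^{\rm dec}=\partial U+\operatorname{span}\{a_{(-1)}a':a,a'\in U_{>0}\}.$$
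Then
$$W^\rho=B_W^\rho+C_1^U(W^\rho),\qquad U=B_V^G+U^{\rm dec}.\tag{6.6}$$

To see this, take $w\in\mathcal F_qW\cap W^\rho$. Its symbol has the form $g_0+\sum f_ig_i$, where the $f_i\in\mathcal P^G$ have positive degree, all $g_i$ are $\rho$-isotypic, and $g_0$ has degree at most $b$. We may take every element homogeneous for the filtration degree.

Lift them by monomials and apply the isotypic projections. This gives $w_0\in B_W^\rho$, $a^i\in U_{>0}$ and $w_i\in W^\rho$ with
$$w-w_0-\sum a^i_{(-1)}w_i\in\mathcal F_{q-1}W.$$
Induction on $q$ proves the first equality. The second is proved in the same way, since an invariant of degree greater than $b$ is a sum of products of two invariants of positive degree.

### Conclusion

The space $B_W$ is spanned by the coefficients of finitely many series $X_W(t)$, with $t$ as in Lemma 6.2 and $r\le b$. Modulo $C_1^U(W)$, that lemma says $\partial_j^KX_W(t)\equiv0$ for each $j$. So each of these series is a polynomial modulo $C_1^U(W)$.

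Hence $B_W$ has finite-dimensional image in
$$W/C_1^U(W)=\bigoplus_\rho W^\rho/C_1^U(W^\rho).$$
Together with (6.6), this proves (b).

For (a), take $W=V$. The space $B_V^G$ is spanned by the coefficients of finitely many $X_V(t)$ with $t$ invariant, and these coefficients lie in $U$. Projection onto invariants gives
$$C_2^U(V)\cap U=C_2^U(U)\subset U^{\rm dec}.$$
Also $(a_k)_{(-1)}U\subset\mathbb Ca_k+U^{\rm dec}$.

By Lemma 6.2, all but finitely many coefficients of $X_V(t)$ therefore lie in $U^{\rm dec}$ plus the span of finitely many vectors $a_k$. By (6.6), $\dim U/U^{\rm dec}<\infty$.

A vertex algebra $U$ of CFT type is strongly generated by any graded complement of $U^{\rm dec}$ in $U_{>0}$ [Li3, §4]. This proves (a). ∎

### Proof of Corollary 3

The group $L$ is finitely generated and torsion-free. So $G=\operatorname{Hom}(L,\mathbb C^\times)$ is a torus, with $U=V^G=F_0\otimes C$. It acts on the summand $\bigoplus_{\alpha\in L}W^{\lambda+\alpha}$ of $W$ through the characters $\alpha$.

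For $V^k(\mathfrak g)$ take $E=\mathfrak g$. The hypothesis of Theorem 2 holds because $e_{(1)}e'=k(e,e')\mathbf 1$. Thus, in both cases, $U/U^{\rm dec}$ and $W^\lambda/C_1^U(W^\lambda)$ are finite-dimensional.

Let $\pi:F_\lambda\otimes\Omega_W^\lambda\to\Omega_W^\lambda$ be the projection onto the top of the Fock module. For homogeneous vectors,
$$\pi\big((f\otimes a)_{(-1)}(f'\otimes w)\big)\in\mathbb C\,a_{(-1-\operatorname{wt}f-\deg f')}w .$$
Hence $\pi$ maps $C_1^U(W^\lambda)$ into $C_1^C(\Omega_W^\lambda)$. For $W=V$ and $\lambda=0$, the same formula and $\pi\partial=\partial\pi$ show that $\pi(U^{\rm dec})\subset C^{\rm dec}$. Since $\pi$ is surjective, both assertions follow. ∎
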